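\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\gauss}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}_{q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\GF}{GF}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\LS}{LS}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\osc}{osc}

\title{An existence theorem for large sets of subspace designs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
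We show that the divisibility conditions for a large set $\LS_q[N](t,k,v)$ are sufficient if $q^{v-2t-1}\ge Ct^{17}$ and each design has at least $Cn\log^8 n$ blocks. Here $n$ is the number of $t$-subspaces and $C$ is an absolute constant.

This is derived from a general theorem on designs in finite homogeneous spaces. It uses no trades and no local decoding. Their role is taken by a lower bound on the degrees of certain representations of the acting group.

As a consequence, the $q$-analog of the halving conjecture holds for all $q\ge Ct^{17}$, and for every $q$ if $v\ge 2t+17\log_2t+C$. Over every finite field, the largest strength of a nontrivial design in dimension $v$ is $v/2-O(\log v)$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{History}
Designs over finite fields go back to Cameron \cite{Cameron} and Delsarte \cite{Delsarte}. Nontrivial examples of strength $t=2$ were found in \cite{Thomas}, and Steiner systems in \cite{BEOVW}. By \cite{FLV}, nontrivial $t$-$(v,k,\lambda)_q$ designs exist if $k>12(t+1)$ and $v\ge ckt$ for a suitable constant $c$. Keevash, Sah and Sawhney \cite{KSS} proved that for fixed $q,t,k,\lambda$, the divisibility conditions are sufficient once $v$ is large.

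Less is known about large sets. Examples with $t=2$ were found by computer in \cite{Braun,BKOW}. Braun, Kiermaier, Kohnert and Laue \cite{BKKL} developed a recursion which produces infinite series of halvings for $t=2$ and $q\in\{3,5\}$, and a series for $q=2$ followed in \cite{KLW}. Among the questions in \cite{BKKL} are the existence of large sets $\LS_q[N](2,3,6)$ and the $q$-analog of Hartman's conjecture \cite{Hartman} that every admissible halving exists.

The work closest to ours is the general theorem of Kuperberg, Lovett and Peled \cite{KLP}, on which \cite{FLV} rests, and its extension to large sets by Lovett, Rao and Vardy \cite{LRV}. They consider $n$ independent linear conditions on a set of $M$ blocks with a transitive group, and they assume that the trades are spanned by trades of size at most $c_3$. For conditions with coefficients $0$ and $1$, and up to logarithmic factors, \cite{KLP} gives designs with $c_3^2n^6$ blocks, and \cite{LRV} gives large sets of $N$ designs if $M\ge c_3^3n^6N^7$.

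For subspace designs, the parameter $c_3$ is a serious obstacle. A trade of strength $t$ has more than $q^{t^2/2}$ blocks \cite{Krotov}. So for $k=t+1$ and $v\le t^2/2+2t$, even the inequality $M\ge c_3n$ fails.

\subsection{Overview}
Our main result for subspace designs is Theorem~\ref{thm:subspace}. It provides an absolute constant $C$ such that for $t<k\le v/2$ and $n=\gauss{v}{t}$, every admissible $\LS_q[N](t,k,v)$ with
\[
q^{v-2t-1}\ge Ct^{17}\qquad\text{and}\qquad \frac1N\gauss{v}{k}\ge Cn\log^8n
\]
exists. None of the five parameters is assumed to be fixed. The first condition is mild, since a nontrivial design needs $v\ge 2t+2$. The second one allows $N$ to be as large as $q^{(k-t)(v-k-t)}/(C\log^8n)$. For some parameters, the divisibility conditions show that this is best possible up to the logarithmic factor.

We draw three consequences.
\begin{enumerate}[(i)]
\item All admissible halvings exist if $q^{v-2t-1}\ge Ct^{17}$ (Corollary~\ref{cor:halving}).
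\item Under the same condition, nontrivial designs exist for every $k$ with $t<k<v-t$, and for no other $k$ (Corollary~\ref{cor:teirlinck}).
\item For every $q$, there are infinitely many triples $(t,k,v)$, with unbounded $t$, for which all admissible designs and all admissible large sets exist (Corollary~\ref{cor:spectrum}).
\end{enumerate}

All this comes from Theorem~\ref{thm:main}, which holds in the setting of \cite{KLP}. It gives partitions into designs with $O(n\log^8n)$ blocks, or with any larger admissible numbers of blocks, and $c_3$ does not occur in it. Instead we assume that the complement of the space of conditions has no invariant subspace of small dimension. For the Graßmannian, this is a comparison of two Gaussian binomial coefficients.

The proof constructs \emph{absorbers}, which are small sets of blocks whose subset sums fill out all lattice points of a zonotope. A random set of blocks turns out to be an absorber. The main point is that the lattice of its integer relations is smoothed by a narrow Gaussian distribution, in the sense of \cite{MR}. We prove this without exhibiting a single relation, by showing that convolution contracts periodic Lipschitz functions.

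Several ideas are borrowed. The use of minimal representation degrees is familiar from quasirandom groups \cite{Gowers}. The interplay of entropy and Lipschitz functions is inspired by \cite{Kleiner}, and the connection between smoothing and mixing on a torus is studied in \cite{DR}. Lemma~\ref{lem:replace} adapts the fragmentation method of \cite{ALWZ,FKNP} in the resampling form of \cite{MNSZ}. Filling a zonotope by rounding and a reserve occurs in \cite{CFP}.

\subsection{Outline}
Section~\ref{sect:prelim} fixes the notation and lists the quoted results. In Section~\ref{sect:sums}, we study the distribution of subset sums of a random set of blocks. Section~\ref{sect:smooth} contains the Smoothing Lemma~\ref{lem:smooth}, which is the only place where representation degrees enter. Absorbers are constructed in Section~\ref{sect:absorb}, leading to the general theorem. It is applied to the Graßmannian in Section~\ref{sect:subspace}, and Section~\ref{sect:conclusion} lists what remains open.

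\section{Preliminaries}\label{sect:prelim}

\subsection{Subspace designs}
Let $q$ be a prime power, $V=\GF(q)^v$, and $1\le t\le k\le v$. We write $\gauss{V}{k}$ for the set of $k$-subspaces of $V$ and $\gauss{v}{k}$ for its size.

\begin{defn}
A \emph{$t$-$(v,k,\lambda)_q$ design} is a subset of $\gauss{V}{k}$ in which each $t$-subspace lies in exactly $\lambda$ members. It is \emph{nontrivial} if it is neither empty nor all of $\gauss{V}{k}$. A \emph{large set} $\LS_q[N](t,k,v)$ is a partition of $\gauss{V}{k}$ into $N$ such designs with a common $\lambda$, and a \emph{halving} if $N=2$.
\end{defn}

A design has $\lambda\gauss{v}{t}/\gauss{k}{t}$ blocks. An integer $\lambda$ with $0<\lambda\le\lambda_{\max}=\gauss{v-t}{k-t}$ is \emph{admissible} if
\[
\gauss{k-i}{t-i}\quad\text{divides}\quad\lambda\gauss{v-i}{t-i}\qquad\text{for }0\le i\le t.
\]
The parameters $\LS_q[N](t,k,v)$ are \emph{admissible} if $N$ divides $\gauss{v-i}{k-i}$ for $0\le i\le t$, or equivalently, if $\lambda_{\max}/N$ is an admissible integer. These conditions are necessary for existence. Parameters for which the object exists are \emph{realizable}.

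Passing to orthogonal complements preserves designs and large sets \cite{Suzuki}. By the $q$-Pascal identity, admissibility of $\LS_q[N](t,k,v)$ is invariant under $k\mapsto v-k$, too, and for $N\ge2$ it forces $t<k<v-t$. For $k=t$ and for $k\ge v-t$, all designs are trivial \cite{Kantor}. So we may assume $t<k\le v/2$.

\begin{lem}\label{lem:grassmann}
Let $t<k\le v/2$.
\begin{enumerate}[(a)]
\item \cite{RCS} If $\lambda$ is admissible, there is an integer-valued function on $\gauss{V}{k}$ whose sum over the $k$-subspaces containing $T$ equals $\lambda$ for every $T\in\gauss{V}{t}$.
\item \cite{Delsarte,James,Kantor} The real functions on $\gauss{V}{k}$ form a direct sum $E_0\oplus\dots\oplus E_k$ of pairwise nonisomorphic irreducible $\GL(V)$-modules with $\dim E_i=\gauss{v}{i}-\gauss{v}{i-1}$. The indicator functions of the sets $\{U\in\gauss{V}{k}\mid T\le U\}$, $T\in\gauss{V}{t}$, form a basis of $E_0\oplus\dots\oplus E_t$.
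\end{enumerate}
\end{lem}

\subsection{Designs in homogeneous spaces}\label{subsect:setting}
Let $G$ be a group acting transitively on a set $B$ of $M$ \emph{blocks}. Let $\cF\le\R^B$ be a $G$-invariant subspace which contains the constant functions and has a basis $f_1,\dots,f_n$ of functions with values in $\{0,1\}$.

\begin{defn}
The \emph{gap} $d$ is the smallest dimension of a nonzero $G$-invariant subspace of $\cF^\perp$.
\end{defn}

Put $\phi(b)=(f_1(b),\dots,f_n(b))^\top$, and $\phi(x)=\sum_b x_b\phi(b)$ for $x\in\R^B$. Subsets of $B$ are identified with their indicator vectors, and vectors indexed by a subset are extended by zero. Let
\[
\Lambda=\phi(\Z^B),\qquad \bar\phi=\phi(B)/M,\qquad \Sigma(W)=\{\phi(X)\mid X\subseteq W\}.
\]
The group $G$ acts linearly on $\R^n$ by $g\phi(b)=\phi(gb)$, and this action preserves $\Lambda$.

\begin{defn}
A set $X\subseteq B$ is an \emph{$\cF$-design of size $a$} if $\phi(X)=a\bar\phi$. A positive integer $a$ is an \emph{admissible size} if $a\bar\phi\in\Lambda$.
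\end{defn}

Since $\cF$ contains the constants, such a design has exactly $a$ elements. For a function $f$ on $B$, let $\av f$ be its average. Let $\Gamma=\frac1M\sum_b\phi(b)\phi(b)^\top$, and let $\Pi$ be the orthogonal projection of $\R^B$ onto $\cF^\perp$.

\begin{lem}\label{lem:leverage}
For all $b\in B$ and $f\in\R^B$, we have $\phi(b)^\top\Gamma^{-1}\phi(b)=n$ and $|f(b)-(\Pi f)(b)|\le n\av|f|$.
\end{lem}

\begin{proof}
The matrix $I-\Pi$ has the entries $\phi(b)^\top\Gamma^{-1}\phi(b')/M$. It has trace $n$ and commutes with $G$, so its diagonal entries equal $n/M$. As it is positive semidefinite, no entry is larger in absolute value.
\end{proof}

\subsection{Samples and parameters}
An \emph{$x$-sample} is a random subset of $B$ containing each block independently with probability $x/M$. We speak of \emph{disjoint samples} if each block is independently put into at most one of several samples, with the respective probabilities. A \emph{$\rho$-subset} of a set $T$ contains each element of $T$ independently with probability $\rho$.

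Logarithms are natural unless a base is given. With a sufficiently large absolute constant $\ell_0\in\Z$, we set
\begin{gather*}
\ell=\lceil\log n\rceil+\ell_0,\qquad s=n\ell^5,\qquad j=50\ell,\qquad K=4j,\qquad D=60\ell,\\
w=jKs/2,\qquad m=s+4Dw,\qquad \varepsilon=e^{-30\ell}.
\end{gather*}
Then $m=O(n\ell^8)$ and $4m\le e^{2\ell}$. Implied constants are absolute and do not depend on $\ell_0$. \emph{With high probability} means with a probability that tends to $1$ as $\ell\to\infty$, uniformly in all other data. In Sections~\ref{sect:sums} to~\ref{sect:absorb} we assume
\[
M\ge 2m\qquad\text{and}\qquad d\ge s.
\]

\subsection{Tools from probability and discrepancy}
The Euclidean norm is denoted by $|\cdot|$, the operator norm by $\|\cdot\|_{\rm op}$, and the semidefinite order by $\preceq$.

\begin{lem}\label{lem:tools}\leavevmode
\begin{enumerate}[(a)]
\item \cite{Tropp} If $Y_i$ are independent random symmetric $r\times r$ matrices with $0\preceq Y_i\preceq I$ and $\sum\E Y_i\succeq\kappa I$, then $\sum Y_i\succeq\frac\kappa2I$ with probability at least $1-re^{-\kappa/8}$.
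\item \cite{Rudelson} If $(\xi_b)_{b\in B}$ are vectors with $|\xi_b|^2\le\delta$ and $A$ is an $x$-sample, then
\[
\E\Bigl\|\sum_{b\in A}\xi_b\xi_b^\top\Bigr\|_{\rm op}\le\frac{2x}{M}\Bigl\|\sum_{b\in B}\xi_b\xi_b^\top\Bigr\|_{\rm op}+O(\delta\log(x+2)).
\]
\item \cite{Banaszczyk,LSV} For every finite family of vectors $y_b\in\R^r$ with $|y_b|\le\beta$ and every $\alpha\in[0,1]$, there is a set $Y$ of indices such that all coordinates of $\alpha\sum_b y_b-\sum_{b\in Y}y_b$ are $O(\beta\sqrt{\log(2r)})$ in absolute value.
\item \cite{JP} If $T_1,\dots,T_r$ are disjoint samples and $\tau$ is a nonnegative decreasing function of a set, then $\E\prod\tau(T_i)\le\prod\E\tau(T_i)$.
\end{enumerate}
\end{lem}

To get (b) in this form, let $Y$ be the sum over $A$. Symmetrization and the matrix Khintchine inequality, applied in the span of the $\#A$ sampled vectors, bound $\E\|Y\|_{\rm op}$ by $\|\E Y\|_{\rm op}+O((\delta\log(x+2)\E\|Y\|_{\rm op})^{1/2})$, and the claim follows.

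We also use symmetrization and the contraction principle for sums with random signs \cite[Lemma~6.3, Theorem~4.12]{LT}, and the Gaussian Poincaré inequality. The latter bounds the variance of $F(\gamma)$ by $\sigma^2\Lip(F)^2$ if $\gamma$ has independent normal coordinates of variance $\sigma^2$.

\section{Subset sums of samples}\label{sect:sums}

Let $0<\rho\le1/2$. For $T\subseteq B$, let $\mu_T$ be the distribution of $\phi(X)$, where $X$ is a $\rho$-subset of $T$. For a distribution $\mu$ on $\Lambda$, let $\mu^b(z)=\mu(z-\phi(b))$. We compare distributions by
\[
\Delta(\mu,\mu')=\sum_z\frac{(\mu(z)-\mu'(z))^2}{\mu(z)+\mu'(z)}.
\]
By Cauchy--Schwarz, $\|\mu-\mu'\|_1^2\le2\Delta(\mu,\mu')$. Both quantities are jointly convex. So they do not increase when $\mu$ and $\mu'$ are convolved with the same distribution.

\begin{lem}[Shift Lemma]\label{lem:shift}
Let $b\in B$, and let $T$ be an $x$-sample with $x\le m$. Let $\mu$ be either $\mu_T$ or $\mu_{T\setminus\{b\}}$, and given $T$, let $Z$ have distribution $\mu$.
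\begin{enumerate}[(a)]
\item $\E\,\Delta(\mu,\mu^b)\le 8n\ell/(\rho x)$.
\item If $\rho x\ge n\ell^3$, then $\Pr\bigl(\mu(Z)>K\mu(Z+\phi(b))\bigr)\le\varepsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
For (a), it is enough to treat $T\setminus\{b\}$. Fix $T$ and let $X$ be a $\rho$-subset of $T$. For $a\in T$, let $I_a$ be the mutual information between $\phi(X)$ and the event $a\in X$. These events are independent, so $\sum_aI_a$ is at most the entropy of $\phi(X)$, which is at most $n\log(\#T+1)$. The function $y\log y$ has second derivative $1/y$, and hence
\[
I_a\ge\tfrac12\rho(1-\rho)\Delta_a\ge\tfrac14\rho\Delta_a,\qquad\text{where }\Delta_a=\Delta(\mu_{T\setminus\{a\}},\mu^a_{T\setminus\{a\}}).
\]
Now take expectations over $T$. The number $\Delta_a$ is independent of the event $a\in T$, and by transitivity its mean does not depend on $a$. We get $\frac14\rho x\,\E\Delta_b\le n\log(x+1)\le2n\ell$.

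For (b), split $T$ at random into $j$ disjoint $(x/j)$-samples $T_i$. Then $\mu=\mu_1*\dots*\mu_j$, where $\mu_i$ belongs to $T_i$ or $T_i\setminus\{b\}$, respectively. We write $Z=Z_1+\dots+Z_j$ accordingly. The number $\tau_i=\|\mu_i-\mu_i^b\|_1$ is a decreasing function of $T_i$, and (a) gives $\E\tau_i\le\sqrt{800/\ell}\le1/2$.

Fix the sets $T_i$, and call $i$ \emph{good} if $\mu_i(Z_i)\le2\mu_i(Z_i+\phi(b))$. The indices are good independently, and $i$ fails with probability at most $\tau_i$. For all $z$ and $i$,
\[
\Pr(Z=z\text{ and $i$ is good})\le2\mu(z+\phi(b)).
\]
So if $\mu(z)>4j\mu(z+\phi(b))$, then at least half of the probability of $Z=z$ comes from outcomes without a good index. By Lemma~\ref{lem:tools}(d), the probability in (b) is at most $2\,\E\prod\tau_i\le2^{1-j}\le\varepsilon$.
\end{proof}

\begin{lem}\label{lem:generate}
With high probability, an $s$-sample $S$ satisfies $\phi(\Z^S)=\Lambda$.
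\end{lem}

\begin{proof}
Let $\Lambda'=\phi(\Z^S)$. If $\phi(b)\notin\Lambda'$, then $\mu_S(Z+\phi(b))=0$. So by Lemma~\ref{lem:shift}(b) with $\rho=1/2$, the expected proportion of such blocks is at most $\varepsilon$.

Suppose $\Lambda'\ne\Lambda$. Choose a prime $p$ with $\Lambda'+p\Lambda\ne\Lambda$, and blocks $b_1,\dots,b_n$ whose images form a basis of $\Lambda/p\Lambda$. For each $g\in G$, some $\phi(gb_i)$ lies outside $\Lambda'$. Averaging over $g$ shows that the above proportion is at least $1/n$. Hence $\Pr(\Lambda'\ne\Lambda)\le n\varepsilon$.
\end{proof}

\begin{lem}[Replacement Lemma]\label{lem:replace}
Let $X$ and $W$ be disjoint samples of expected sizes $s/2$ and $w$. Then $\phi(X)\in\Sigma(W)$ with probability at least $1-e^{-\ell}$.
\end{lem}

\begin{proof}
Split $W$ into disjoint samples $W_1,\dots,W_j$ of expected size $Ks/2$. Put $\rho=1/(K+1)$ and $X_0=X$. In round $i$, let $T_i=X_{i-1}\cup W_i$. Using fresh randomness, draw $X_i$ as a $\rho$-subset of $T_i$ conditioned on $\phi(X_i)=\phi(X_{i-1})$.

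We claim that $X_i,W_{i+1},\dots,W_j$ are disjoint samples of the original expected sizes. If this holds for $i-1$, then given $T_i,W_{i+1},\dots,W_j$, the set $X_{i-1}$ is a $\rho$-subset of $T_i$. Resampling it conditionally on its sum preserves this distribution, which proves the claim.

Condition on $b\in X_{i-1}$, and put $\mu=\mu_{T_i\setminus\{b\}}$ and $Z=\phi(X_{i-1}\setminus\{b\})$. These are distributed as in Lemma~\ref{lem:shift}, with $\rho x=s/2$. Given all samples and the earlier rounds, the odds for $b\in X_i$ are
\[
\frac{\rho\,\mu(Z)}{(1-\rho)\,\mu(Z+\phi(b))}=\frac{\mu(Z)}{K\mu(Z+\phi(b))}.
\]
They exceed $1$ with probability at most $\varepsilon$. Since $W_i$ is disjoint from $X_0$, it follows that
\[
\E\,\#(X_0\cap X_i)\le\tfrac12\E\,\#(X_0\cap X_{i-1})+\varepsilon s/2.
\]
Thus $\E\,\#(X_0\cap X_j)\le(2^{-j}+\varepsilon)s\le e^{-\ell}$. If the intersection is empty, then $X_j\subseteq W$ and $\phi(X_j)=\phi(X)$.
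\end{proof}

\section{Smoothing}\label{sect:smooth}

For $S\subseteq B$, let
\[
\cK=\{x\in\R^S\mid\phi(x)=0\}\qquad\text{and}\qquad L=\cK\cap\Z^S.
\]
The orthogonal complement $\cK^\perp$ in $\R^S$ consists of the restrictions of the functions in $\cF$. We call a bounded measurable function $F$ on $\R^S$ \emph{periodic} if it is invariant under translations by $L+\cK^\perp$. Let $\sigma=10$, and let $\gamma\in\R^S$ have independent centered normal coordinates of variance $\sigma^2$. We put
\[
\bar F(y)=\E F(y+\gamma)\qquad\text{and}\qquad\osc F=\sup F-\inf F.
\]

\begin{lem}\label{lem:contract}
With high probability, an $s$-sample $S$ has the following property. Every periodic Lipschitz function $F$ satisfies
\[
\Lip(\bar F)\le\tfrac14\Lip(F)+e^{-19\ell}\osc F.
\]
\end{lem}

\begin{proof}
The idea is to extend the discrete gradient of $\bar F$ to a function $u$ on all of $B$, and to show that $u$ is close to $\cF$.

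Write $S=S_1\cup\dots\cup S_{2j}$ with independent, possibly overlapping samples $S_i$ of a common expected size. This size lies between $s/(2j)$ and $s$. By Lemma~\ref{lem:generate}, we may assume $\phi(\Z^S)=\Lambda$. For each $b\in B$, choose $g_b\in\Z^S$ with $\phi(g_b)=\phi(b)$, taking the unit vector if $b\in S$. For a periodic Lipschitz function $F$, let
\[
u(b)=\E\bigl(F(\gamma+g_b)-F(\gamma)\bigr),
\]
and let $\nu^2$ be the variance of $F(\gamma)$. The exceptional events below will not depend on $F$.

\emph{Step 1: Each $S_i$ confines $u$ to an ellipsoid.}
We use the notation of Section~\ref{sect:sums} with $\rho=1/2$. For $T\subseteq B$ and $b\in B$, put
\[
\psi_{T,b}(z)=\frac{\mu_T^b(z)}{\mu_T(z)}-1\qquad\text{if }\mu_T(z)>0\text{ and }\mu^b_T(z)\le K\mu_T(z),
\]
and $\psi_{T,b}(z)=0$ otherwise. Let $e(T,b)$ be the $\mu_T^b$-measure of the set where $\mu_T^b>K\mu_T$. Then for every bounded function $f$ on $\Lambda$,
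\begin{equation}\label{eq:score}
\Bigl|\sum_z f(z)(\mu_T^b(z)-\mu_T(z))-\sum_zf(z)\psi_{T,b}(z)\mu_T(z)\Bigr|\le e(T,b)\sup|f|.
\end{equation}
Moreover, $\sum_z\psi_{T,b}(z)^2\mu_T(z)\le(K+1)\Delta(\mu_T,\mu_T^b)$.

Let $T$ be a $\frac12$-subset of $S_i$ and $X$ a $\frac12$-subset of $T$. We define a positive semidefinite matrix $Q_i$ and a function $e_i$, both depending only on $S_i$, by
\begin{align*}
Q_i(b,b')&=\E\bigl(\psi_{T,b}(\phi(X))\psi_{T,b'}(\phi(X))\mid S_i\bigr),\\
e_i(b)&=\E\bigl(e(T,b)\mid S_i\bigr).
\end{align*}
Unconditionally, $T$ is a sample of expected size at least $s/(4j)$. So Lemma~\ref{lem:shift} gives
\begin{equation}\label{eq:means}
\E Q_i(b,b)\le\delta=O(\ell^{-2})\qquad\text{and}\qquad\E e_i(b)\le\varepsilon.
\end{equation}

Next, we extract a Bernoulli part from $\gamma$, as in \cite{McDonald}. Let $p$ be the density of a coordinate of $\gamma$. The function $\min(p(y),p(y+1))$ has integral at least $1/2$. If $p_1$ is its normalization, then $p(y)\ge\frac14(p_1(y)+p_1(y-1))$. Hence a coordinate can be written as $\gamma'_b+\omega_b\beta_b$, where $\omega_b$ and $\beta_b$ are uniform on $\{0,1\}$ and $\beta_b$ is independent of $(\gamma'_b,\omega_b)$. Doing so for all $b\in S_i$, we get $\gamma=\gamma'+X$. Here $T=\{b\in S_i\mid\omega_b=1\}$ is a $\frac12$-subset of $S_i$, and given $\gamma'$ and $T$, the set $X$ is a $\frac12$-subset of $T$.

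Given $\gamma'$ and $T$, apply \eqref{eq:score} to the function $f$ with $f(\phi(x))=F(\gamma'+x)-\bar F(0)$ for $x\in\Z^S$. It is well defined since $F$ is invariant under $L$. After averaging, we obtain
\[
u(b)=\E\bigl((F(\gamma)-\bar F(0))\,\psi_{T,b}(\phi(X))\bigr)+r_i(b),\qquad|r_i(b)|\le e_i(b)\osc F.
\]
By Cauchy--Schwarz,
\begin{equation}\label{eq:ellipsoid}
\bigl(h^\top(u-r_i)\bigr)^2\le\nu^2\,h^\top Q_ih\qquad\text{for all }h\in\R^B.
\end{equation}

\emph{Step 2: The average ellipsoid is small on $\cF^\perp$.}
The matrix $Q=\Pi(\E Q_i)\Pi$ is positive semidefinite and commutes with $G$. Its trace is at most $\delta M$, so its diagonal entries are at most $\delta$. Each eigenspace for a nonzero eigenvalue is an invariant subspace of $\cF^\perp$, and thus has dimension at least $d$. Therefore $\|Q\|_{\rm op}\le\delta M/d$.

Let $A=S_{j+1}\cup\dots\cup S_{2j}$, which is a sample of expected size at most $s\le d$. Write $Q$ as a Gram matrix and apply Lemma~\ref{lem:tools}(b). The principal submatrix of $Q$ on $A$ has expected norm at most $2\delta+O(\delta\ell)=O(1/\ell)$. So with high probability its norm is at most $\eta=\ell^{-1/2}$, and $\#A\le2s$.

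\emph{Step 3: The intersection of the ellipsoids is small.}
Fix such a set $A$. For $i\le j$, let $Q_i'$ be the principal submatrix of $\Pi Q_i\Pi$ on $A$. These matrices are independent and satisfy $\E Q'_i\preceq\eta I$. Put $Y_i=\eta(Q_i'+\eta I)^{-1}$. Then $0\preceq Y_i\preceq I$, and $\E Y_i\succeq\frac12I$ by the operator convexity of the inverse. By Lemma~\ref{lem:tools}(a),
\begin{equation}\label{eq:sumY}
Y_1+\dots+Y_j\succeq\tfrac j4I
\end{equation}
with probability at least $1-2se^{-j/16}\ge1-e^{-\ell}$.

Let $y$ and $y_i$ be the restrictions of $\Pi u$ and $\Pi(u-r_i)$ to $A$. We apply \eqref{eq:ellipsoid} to $h=\Pi Y_iy_i$. As $Y_iQ_i'Y_i\preceq\eta Y_i$, this gives $(y_i^\top Y_iy_i)^2\le\nu^2\eta\,y_i^\top Y_iy_i$. Hence $|Y_i^{1/2}y_i|\le\sqrt\eta\,\nu$, and
\[
|Y_i^{1/2}y|\le\sqrt\eta\,\nu+|y-y_i|.
\]
By Lemma~\ref{lem:leverage},
\[
|y-y_i|\le\osc F\cdot\sum_{a\in A}\bigl(e_i(a)+n\av e_i\bigr).
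\]
By \eqref{eq:means}, the last sum has expectation at most $2s(n+1)\varepsilon$. So with high probability it is at most $e^{-20\ell}$ for all $i\le j$. Together with \eqref{eq:sumY}, we find $|y|\le2\sqrt\eta\,\nu+2e^{-20\ell}\osc F$.

The same holds with $S_1\cup\dots\cup S_j$ in place of $A$. Thus, with high probability, for all $F$,
\begin{equation}\label{eq:Pu}
\bigl|(\Pi u)|_S\bigr|\le4\sqrt\eta\,\nu+4e^{-20\ell}\osc F.
\end{equation}

\emph{Step 4: From differences to derivatives.}
For $b\in S$, we have $u(b)-\partial_b\bar F(0)=\E(F(\gamma)\chi_b)$ with
\[
\chi_b=\exp\Bigl(\frac{\gamma_b}{\sigma^2}-\frac1{2\sigma^2}\Bigr)-1-\frac{\gamma_b}{\sigma^2}.
\]
The $\chi_b$ are independent with mean $0$ and variance $e^{1/\sigma^2}-1-\sigma^{-2}\le\sigma^{-4}$. By Bessel's inequality, $u|_S$ has distance at most $\nu/\sigma^2$ from $\nabla\bar F(0)$.

Since $F$ is periodic, $\nabla\bar F(0)$ lies in $\cK$. So it is orthogonal to $(u-\Pi u)|_S$, and its norm is at most its distance from that vector. Now \eqref{eq:Pu} yields
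\[
|\nabla\bar F(0)|\le(\sigma^{-2}+4\sqrt\eta)\,\nu+4e^{-20\ell}\osc F.
\]
The Poincaré inequality gives $\nu\le\sigma\Lip(F)$, and $\sigma^{-1}+4\sigma\sqrt\eta\le1/4$. The claim follows by applying this bound to all translates of $F$.
\end{proof}

From now on, $\gamma^*$ denotes a vector with independent centered normal coordinates of variance $4\ell\sigma^2=400\ell$.

\begin{lem}[Smoothing Lemma]\label{lem:smooth}
With high probability, an $s$-sample $S$ has the following property. For every measurable set $\Omega\subseteq\R^S$ with $\Omega+L=\Omega$ and every $g\in\cK$,
\[
|\Pr(\gamma^*+g\in\Omega)-\Pr(\gamma^*\in\Omega)|\le e^{-\ell}.
\]
\end{lem}

\begin{proof}
Assume the conclusion of Lemma~\ref{lem:contract} and $\#S\le2s$. Put $R_0=8\sigma\sqrt{\#S}$, so that $\E|\gamma|\le R_0/8$ and $R_0\le e^{2\ell}$.

We claim that every point has distance less than $R_0$ from $L+\cK^\perp$. Otherwise there is a point $y$ with $|y|=R_0$ whose distance is exactly $R_0$. Let $F$ be the minimum of $R_0$ and the distance from $L+\cK^\perp$. Then $|\bar F-F|\le R_0/8$ everywhere, so $\bar F(y)-\bar F(0)\ge3R_0/4$. But Lemma~\ref{lem:contract} gives $\Lip(\bar F)<3/4$, a contradiction.

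Hence all periodic Lipschitz functions satisfy $\osc F\le R_0\Lip(F)$, and therefore $\Lip(\bar F)\le e^{-1}\Lip(F)$. Any periodic $F$ with values in $[0,1]$ has $\Lip(\bar F)\le1/\sigma$. After $4\ell$ convolutions, we see that the function $y\mapsto\E F(y+\gamma^*)$ has oscillation at most $R_0e^{1-4\ell}\le e^{-\ell}$.

Finally, let $F(y)$ be the probability that $\Omega$ contains the sum of the $\cK$-component of $y$ and the $\cK^\perp$-component of $\gamma^*$. This function is periodic. The two components of $\gamma^*$ are independent, so $\E F(g+\gamma^*)=\Pr(\gamma^*+g\in\Omega)$ for all $g\in\cK$.
\end{proof}

\section{Absorbers}\label{sect:absorb}

\subsection{The zonotope of a sample}
The following estimate is in the spirit of \cite{BLM}.

\begin{lem}\label{lem:zonotope}
Let $T$ be an $x$-sample with $s\le x\le m$. With high probability, the following holds.
\begin{enumerate}[(a)]
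\item $\#T\le2x$, and $\Gamma_T=\sum_{b\in T}\phi(b)\phi(b)^\top$ satisfies $\Gamma_T\succeq\frac x2\Gamma$.
\item For all $f\in\cF$ with $\av|f|\le1$,
\[
\Bigl|\sum_{b\in T}f(b)-x\av f\Bigr|\le\frac s{100}\quad\text{and}\quad\Bigl|\sum_{b\in T}|f(b)|-x\av|f|\Bigr|\le\frac s{100}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
By Chernoff's bound and Lemmas~\ref{lem:leverage} and~\ref{lem:tools}(a), part (a) fails with probability at most $e^{-10\ell}$.

For (b), let $\epsilon\in\{\pm1\}^T$ be uniformly random, and put
\[
\mathcal R=\E\sup_f\Bigl|\sum_{b\in T}\epsilon_bf(b)\Bigr|,
\]
where $f$ is as in (b). By symmetrization and contraction, the supremum of either deviation in (b) has expectation at most $4\mathcal R$.

Suppose that (a) holds, and let $H$ be the orthogonal projection of $\R^T$ onto the restrictions of $\cF$. The squared norm of its row $b$ is $\phi(b)^\top\Gamma_T^{-1}\phi(b)\le2n/x$. So the mean of $\|H\epsilon\|_\infty$ over $\epsilon$ is $O(\sqrt{n\ell/x})$. Furthermore,
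\[
\Bigl|\sum_{b\in T}\epsilon_bf(b)\Bigr|=\Bigl|\sum_{b\in T}(H\epsilon)_bf(b)\Bigr|\le\|H\epsilon\|_\infty\sum_{b\in T}|f(b)|.
\]
If (a) fails, we use the bound $n\cdot\#T$ from Lemma~\ref{lem:leverage}, which contributes at most $1$ to $\mathcal R$. Altogether $\mathcal R\le O(\sqrt{n\ell/x})(x+4\mathcal R)+1$. Hence $\mathcal R=O(\sqrt{n\ell m})=O(s/\sqrt\ell)$, and Markov's inequality gives (b).
\end{proof}

\subsection{Construction of absorbers}
We equip $\R^n$ with the norm
\[
\|z\|=\max\{\theta^\top z\mid\theta\in\R^n,\ \av|\theta^\top\phi|\le1\}.
\]

\begin{defn}
A triple $(S,W^+,W^-)$ of disjoint subsets of $B$ with union $U$ is an \emph{absorber} if it has the following properties.
\begin{enumerate}[({A}1)]
\item $\|\phi(S)-s\bar\phi\|\le s/100$ and $\|\phi(W^\pm)-2Dw\bar\phi\|\le s/100$.
\item Every $z$ with $\|z\|\le s/8$ lies in $\phi([-\frac14,\frac14]^S)$.
\item For all $B'\subseteq B$ and $\alpha\in[0,1]$, there is a subset $Y\subseteq B'$ with $\alpha\phi(B')-\phi(Y)\in\phi([-\frac14,\frac14]^S)$.
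\item Every point of $\Lambda$ in $\phi(W^-)+\phi([0,1]^S)$ lies in $\Sigma(U)$.
\end{enumerate}
\end{defn}

\begin{lem}[Absorber Lemma]\label{lem:absorber}
Disjoint samples $S,W^+,W^-$ of expected sizes $s,2Dw,2Dw$ form an absorber with high probability.
\end{lem}

\begin{proof}
Property (A1) is the first inequality in Lemma~\ref{lem:zonotope}(b). By the second one, $\|z\|\le s/8$ implies $\theta^\top z\le\frac14\sum_{b\in S}|\theta^\top\phi(b)|$ for all $\theta$. The right hand side is the support function of $\phi([-\frac14,\frac14]^S)$, so (A2) holds.

For $b\in B$, let $y_b\in\R^S$ be the shortest solution of $\phi(y_b)=\phi(b)$. By Lemma~\ref{lem:zonotope}(a), $|y_b|^2=\phi(b)^\top\Gamma_S^{-1}\phi(b)\le2n/s$. Now Lemma~\ref{lem:tools}(c) gives (A3), since $\sqrt{n\ell/s}=\ell^{-2}$.

We turn to (A4). Write $[y]=\lfloor y+\frac12\rfloor$, applied coordinatewise, and put
\[
\Omega^\pm=\{y\in\R^S\mid\phi([y])+D\phi(S)\in\Sigma(W^\pm)\}.
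\]
These sets are invariant under $L$. We claim that $\gamma^*\in\Omega^\pm$ with high probability, taken over both the samples and $\gamma^*$.

Let $x$ arise from $[\gamma^*]$ by truncating the coordinates to $[-D,D]$. The probability of $x\ne[\gamma^*]$ is at most $2se^{-D^2/(800\ell)}\le e^{-\ell}$. For each $b\in S$, choose a uniformly random subset of $\{1,\dots,2D\}$ of size $D+x_b$. Let $X_h$ consist of the blocks whose subset contains $h$. Then
\[
\phi(x)+D\phi(S)=\phi(X_1)+\dots+\phi(X_{2D}).
\]
Since $x_b$ is symmetrically distributed, each single $X_h$ is a $\frac12$-subset of $S$. Split $W^\pm$ into $2D$ disjoint $w$-samples $W_h^\pm$. By Lemma~\ref{lem:replace}, $\phi(X_h)\in\Sigma(W^\pm_h)$ for all $h$, except with probability $2De^{-\ell}$. This proves the claim.

By Markov's inequality, with high probability the samples are such that $\Pr(\gamma^*\in\Omega^\pm)\ge0.9$ for both signs. We fix such samples, for which moreover the conclusions of Lemmas~\ref{lem:generate} and~\ref{lem:smooth} hold.

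Let $u\in[0,1]^S$ with $\phi(u)\in\Lambda$ be arbitrary. Choose $g\in\Z^S$ with $\phi(g)=\phi(u)$. Then $u-g\in\cK$, and by the Smoothing Lemma, $\Pr(\gamma^*+u-g\in\Omega^-)\ge0.8$. So there is a point $y\in\Omega^+$ with $y+u-g\in\Omega^-$. In other words, there are sets $X^\pm\subseteq W^\pm$ with
\begin{align*}
\phi(X^+)&=\phi([y])+D\phi(S),\\
\phi(X^-)&=\phi([y+u])-\phi(u)+D\phi(S).
\end{align*}
The vector $[y+u]-[y]$ has entries $0$ and $1$, so it is a subset $X$ of $S$. Subtracting the two equations, we get
\[
\phi(W^-)+\phi(u)=\phi\bigl(X\cup X^+\cup(W^-\setminus X^-)\bigr).\qedhere
\]
\end{proof}

\subsection{Partitions into designs}

\begin{thm}\label{thm:main}
There is an absolute constant $C_0$ with the following property. Let $B$, $G$ and $\cF$ be as in Section~\ref{subsect:setting}, with $\dim\cF=n$ and gap
\[
d\ge C_0\,n\log^8(2n).
\]
Let $\#B=a_1+\dots+a_N$ with admissible sizes $a_i\ge C_0\,n\log^8(2n)$. Then $B$ can be partitioned into $\cF$-designs of the sizes $a_1,\dots,a_N$.
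\end{thm}

\begin{proof}
Fix $\ell_0$ so large that Lemma~\ref{lem:absorber} holds with probability at least $1/2$. Choose $C_0$ such that $C_0n\log^8(2n)\ge2m$ for all $n$. We may assume $a_1\le\dots\le a_N$.

As $M\ge2Nm$, we can draw $2N$ mutually disjoint triples of samples as in Lemma~\ref{lem:absorber}. In some outcome, at least $N$ of them are absorbers. So there are absorbers $(S_i,W_i^+,W_i^-)$, $1\le i\le N$, whose unions $U_i$ are pairwise disjoint.

We remove the designs one at a time. Before step $i$, the set $B_i$ of remaining blocks will satisfy
\[
U_i\cup\dots\cup U_N\subseteq B_i\qquad\text{and}\qquad\phi(B_i)=(a_i+\dots+a_N)\bar\phi.
\]
This is true for $B_1=B$. Let $i<N$, and put
\[
B'=B_i\setminus(U_i\cup\dots\cup U_N),\qquad\alpha=\frac{a_i-m/2}{\sum_{h\ge i}(a_h-m)}.
\]
From $a_h\ge a_i\ge2m$ we get $\alpha(N-i+1)\le3/2$, and in particular $\alpha\in[0,1]$. Let $c=\phi(W_i^-)+\frac12\phi(S_i)$. Then
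\[
z=a_i\bar\phi-\alpha\phi(B')-c=\alpha\sum_{h\ge i}\bigl(\phi(U_h)-m\bar\phi\bigr)+\Bigl(\frac m2\bar\phi-c\Bigr),
\]
and (A1) gives $\|z\|\le\frac32\cdot\frac{3s}{100}+\frac{s}{50}<\frac s8$. By (A2) and (A3), there is a subset $Y\subseteq B'$ with
\[
a_i\bar\phi-\phi(Y)=c+z+\bigl(\alpha\phi(B')-\phi(Y)\bigr)\in\phi(W_i^-)+\phi([0,1]^{S_i}).
\]
This point lies in $\Lambda$ because $a_i$ is admissible. By (A4), it equals $\phi(X)$ for some $X\subseteq U_i$. So $X\cup Y$ is a design of size $a_i$, and $B_{i+1}=B_i\setminus(X\cup Y)$ has the required properties. In the end, $B_N$ is a design of size $a_N$.
\end{proof}

\section{Large sets of subspace designs}\label{sect:subspace}

In this section, $C$ denotes a sufficiently large absolute constant, which may change from one statement to the next. We put $n=\gauss{v}{t}$ and $y=q^{v-2t-1}$. For $v\ge2t+2$, we have $v\le4t(v-2t-1)$, and hence $\log n\le tv\log q\le4t^2\log y$. Since $\log^8y=O(y^{1/17})$, for every constant $c$ there is a constant $C$ such that for all $N\ge1$,
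\begin{equation}\label{eq:y}
y\ge CN^2t^{17}\quad\Longrightarrow\quad y\ge cN\log^8n.
\end{equation}

\begin{thm}\label{thm:subspace}
Let $1\le t<k\le v/2$ and $q^{v-2t-1}\ge Ct^{17}$, and put $R=C\log^8\gauss{v}{t}$. Let $\lambda_{\max}=\lambda_1+\dots+\lambda_N$ with admissible integers $\lambda_i\ge R\gauss{k}{t}$. Then $\gauss{V}{k}$ can be partitioned into $N$ designs with the parameters $t$-$(v,k,\lambda_i)_q$. In particular:
\begin{enumerate}[(a)]
\item Every admissible $\LS_q[N](t,k,v)$ with $\gauss{v}{k}/N\ge R\gauss{v}{t}$ is realizable. This inequality holds if $N\le q^{(k-t)(v-k-t)}/R$.
\item A $t$-$(v,k,\lambda)_q$ design exists for every admissible $\lambda$ with $R\gauss{k}{t}\le\lambda\le\lambda_{\max}-R\gauss{k}{t}$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $B=\gauss{V}{k}$, $G=\GL(V)$ and $\cF=E_0\oplus\dots\oplus E_t$, with the basis from Lemma~\ref{lem:grassmann}(b). The $\cF$-designs of size $\lambda n/\gauss{k}{t}$ are exactly the $t$-$(v,k,\lambda)_q$ designs. By Lemma~\ref{lem:grassmann}(a), the sizes $a_i=\lambda_in/\gauss{k}{t}\ge Rn$ are admissible.

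For $i\le v/2$, we have
\begin{equation}\label{eq:ratio}
\gauss{v}{i}\Big/\gauss{v}{i-1}=\frac{q^{v-i+1}-1}{q^i-1}\ge q^{v-2i+1}\ge2.
\end{equation}
Every nonzero invariant subspace of $\cF^\perp$ contains some $E_i$ with $t<i\le k$. Therefore $d\ge\frac12\gauss{v}{t+1}\ge\frac12yn$. By \eqref{eq:y}, Theorem~\ref{thm:main} applies.

Part (a) is the case of equal indices, and the product of \eqref{eq:ratio} over $t<i\le k$ gives $\gauss{v}{k}/n\ge q^{(k-t)(v-k-t)}$. Part (b) is the case $N=2$.
\end{proof}

\begin{rem}\leavevmode
\begin{enumerate}[(i)]
\item If $\gauss{v}{t}$ and $\gauss{k}{t}$ are coprime, the size of every design is a multiple of $\gauss{v}{t}$. For these parameters, the bound in (a) is best possible up to the factor $R$.
\item Theorem~\ref{thm:main} also covers ordinary block designs. Let $t<k\le v/2$, $R=C(t\log v)^8$ and $v\ge tR$. Then every admissible $\LS[N](t,k,v)$ with $\binom vk/N\ge R\binom vt$ is realizable. Indeed, Lemma~\ref{lem:grassmann} holds for the symmetric group, with part (a) due to \cite{GJ,Wilson}. Here $\dim E_i=\binom vi\frac{v-2i+1}{v-i+1}$. This is at least $\frac12\binom v{t+1}$ for $i\in\{t+1,t+2\}$, and at least $\frac1v\binom v{t+3}\ge\binom v{t+1}$ for larger $i$. So $d\ge\frac R8\binom vt$.
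\end{enumerate}
\end{rem}

\begin{cor}\label{cor:halving}
Every admissible $\LS_q[N](t,k,v)$ with $q^{v-2t-1}\ge CN^2t^{17}$ is realizable. In particular, an admissible halving $\LS_q[2](t,k,v)$ exists if $q\ge Ct^{17}$, and it exists if $v\ge2t+17\log_2t+C$.
\end{cor}

\begin{proof}
We may assume $N\ge2$ and $t<k\le v/2$, so that $v\ge2t+2$. Since $(k-t)(v-k-t)\ge v-2t-1$, the claim follows from Theorem~\ref{thm:subspace}(a) and \eqref{eq:y}.
\end{proof}

\begin{ex}
The parameters $\LS_q[N](2,3,6)$ are admissible for every divisor $N$ of $q^2+1$. By Theorem~\ref{thm:subspace}, they are realizable whenever $N\le q/(C\log^8q)$.
\end{ex}

The next statement is a $q$-analog of Teirlinck's theorem with an almost optimal range.

\begin{cor}\label{cor:teirlinck}
Let $q^{v-2t-1}\ge Ct^{17}$. Then a nontrivial $t$-$(v,k,\lambda)_q$ design exists for some $\lambda$ if and only if $t<k<v-t$. For every $q$ and $v\ge4$, the largest strength of a nontrivial design in $\GF(q)^v$ is $v/2-O(\log v)$, uniformly in $q$.
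\end{cor}

\begin{proof}
The necessity was noted in Section~\ref{sect:prelim}. Conversely, let $t<k\le v/2$. For $0\le i\le t$, we have
\[
\gauss{v-i}{k-i}=\prod_{h=1}^{k-i}\frac{q^{v-k+h}-1}{q^h-1}.
\]
The exponent $v-t$ occurs in the numerator, and all exponents in the denominator are smaller. So the cyclotomic value $N=\Phi_{v-t}(q)\ge2$ divides all these numbers. Hence $\lambda=\lfloor N/2\rfloor\lambda_{\max}/N$ is admissible, and it lies between $\lambda_{\max}/3$ and $\lambda_{\max}/2$. Moreover,
\[
\lambda_{\max}\Big/\gauss{k}{t}=\gauss{v}{k}\Big/n\ge y\ge3R
\]
by \eqref{eq:y}. Now Theorem~\ref{thm:subspace}(b) gives the design. For the last claim, note that $2^{v-2t-1}\ge Cv^{17}$ holds for some $t=v/2-O(\log v)$, while a nontrivial design has $t\le v/2-1$.
\end{proof}

If the smallest admissible index is at least $R\gauss{k}{t}$, Theorem~\ref{thm:subspace} leaves no case open. We give a family where this happens.

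\begin{cor}\label{cor:spectrum}
Let $v>t$, let $p_1,\dots,p_r\le t+1$ be distinct prime divisors of $v-t$, and let $c=\sum(p_i-1)-t$. If $q^c\ge C(tv\log q)^9$, then all admissible $t$-$(v,t+1,\lambda)_q$ designs and all admissible large sets $\LS_q[N](t,t+1,v)$ exist.
\end{cor}

\begin{proof}
From $v-t\ge\prod p_i\ge1+\sum(p_i-1)$ we get $v-2t-1\ge c\ge1$. So $q^{v-2t-1}\ge Ct^{17}$ and $q^c\ge2R$.

Let $\lambda$ be admissible and let $p$ be one of the primes. The divisibility condition for $i=t+1-p$ says that $\Phi_p(q)$ divides $\lambda\gauss{v-t+p-1}{p-1}$. As a polynomial in $q$, the last factor takes the value $1$ at every primitive $p$-th root of unity. So it is congruent to $1$ modulo $\Phi_p(q)$, and $\Phi_p(q)$ divides $\lambda$. The numbers $\Phi_{p_i}(q)$ are pairwise coprime, and therefore
\[
\lambda\ge q^{t+c}\ge\tfrac12q^c\gauss{t+1}{t}\ge R\gauss{t+1}{t}.
\]
Thus Theorem~\ref{thm:subspace} applies to every decomposition of $\lambda_{\max}$ into admissible integers.
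\end{proof}

\begin{ex}\leavevmode
\begin{enumerate}[(i)]
\item For $t=2$ and $v=8$, the primes $2$ and $3$ give $c=1$. So an $\LS_q[q^2-q+1](2,3,8)$ exists for all sufficiently large $q$. The case $q=2$ is the large set found in \cite{BKOW}.
\item Let $t$ be sufficiently large, and choose two primes $p_1,p_2$ between $0.9t$ and $t$. Then Corollary~\ref{cor:spectrum} applies to every $q$ and every $v\equiv t\pmod{p_1p_2}$ with $t<v\le2^{t/20}$.
\end{enumerate}
\end{ex}

\section{Conclusion}\label{sect:conclusion}
Our constants are large and the exponents have not been optimized. The following problems are not settled by this article.
\begin{enumerate}[(i)]
\item Does every admissible halving exist when $q^{v-2t-1}<Ct^{17}$? A test case is $\LS_3[2](6,7,14)$.
\item Theorem~\ref{thm:subspace} needs designs with more blocks than there are $t$-subspaces. So it does not reach Steiner systems, or the large sets $\LS_q[q^2+1](2,3,6)$ asked for in \cite{BKKL}. Can absorbers be combined with a prescribed algebraic structure to get below this size?
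\item What is the smallest possible exponent of the logarithm in Theorem~\ref{thm:main}?
\item The Replacement Lemma and the Smoothing Lemma are not constructive. Can the partition be found in time polynomial in the number of blocks?
\end{enumerate}

\end{document}
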